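\documentclass[runningheads,a4paper]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,booktabs,a4wide}

\newcommand{\eps}{\varepsilon}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\prob}{\ensuremath{1\,|\,r_j,pmtn\,|\,\sum f_j+E}}

\begin{document}

\title{General Scheduling under Time-of-Use Tariffs:\\ A QPTAS, but No PTAS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{General Scheduling under Time-of-Use Tariffs}
\institute{}
\maketitle

\begin{abstract}
We study preemptive single-machine scheduling in which every job has a release
date and an arbitrary non-decreasing cost function of its completion time, and
every time slot in use is charged a tariff. This covers weighted flow time plus
energy cost and, for zero tariffs, the General Scheduling Problem of Bansal and
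Pruhs. For quasi-polynomially bounded processing times we give a deterministic
$(1+\eps)$-approximation in quasi-polynomial time. The best previous ratio under
these conditions was $2+\eps$, even without tariffs. The algorithm rests on a
separator theorem for near-optimal schedules, which we derive from the
submodularity of the slack of time intervals. We also show that both
restrictions in the result are necessary. With unbounded processing times the
General Scheduling Problem is APX-hard. Under the Exponential Time Hypothesis it
has no polynomial-time approximation scheme even if all numbers are polynomially
bounded.
\end{abstract}

\section{Introduction}

When the price of energy or computing time changes over the day, a scheduler can
save money by letting work wait. How much the waiting hurts depends on the job.
Requests arrive at different times, some are judged by their response time, and
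others carry a penalty for missing a due date. A useful model has to weigh such
job-specific costs against the tariff.

Chen, Megow, Rischke, Stougie and Verschae~\cite{CMRSV} settled this trade-off on
one machine for total (weighted) completion time when all jobs are available from
the start. They asked what happens with release dates and with other objectives,
such as flow time. We study all min-sum objectives at once. This leads to a basic
question that is open already without tariffs: does preemptive single-machine
scheduling with release dates and general cost functions admit an approximation
scheme? We answer it for both polynomial and quasi-polynomial running time.

\subsection{Problem definition}

There are $n$ jobs. Job $j$ has an integer release date $r_j\ge0$, an integer
processing time (or \emph{size}) $p_j\ge1$, and a non-decreasing cost function
$f_j$ with values in $\mathbb Q_{\ge0}\cup\{\infty\}$ that can be evaluated in
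polynomial time. Let $P=\max_jp_j$, and let $p(S)$ be the total size of a job set
$S$. The time horizon consists of unit slots. It is divided into $K$ intervals,
and all slots of an interval have the same non-negative \emph{tariff}.

A schedule processes the jobs preemptively on one machine, none before its release
date. Its cost is $\sum_jf_j(C_j)+E$, where $C_j$ is the completion time of $j$
and $E$ is the sum of the tariffs of the slots in use. We denote the problem of
minimizing this cost by \prob{} and assume that the optimum is finite. We may
also assume that preemptions occur at integer times: use the completion times of
any schedule as deadlines, and run the earliest-deadline rule in the same slots.

Weighted flow time is the case $f_j(t)=w_j(t-r_j)$. Weighted completion time,
weighted tardiness, powers of flow time and hard deadlines are covered as well.
The case of zero tariffs is the \emph{General Scheduling Problem} (GSP).

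\subsection{Related work}

Wan and Qi~\cite{WQ} studied non-preemptive scheduling with time slot costs.
Kulkarni and Munagala~\cite{KM} considered flow time plus tariffs online, with
speed augmentation. For the preemptive offline problem without release dates,
Chen et al.~\cite{CMRSV} gave an exact polynomial-time algorithm for $\sum C_j+E$
and a polynomial-time approximation scheme (PTAS) for $\sum w_jC_j+E$.

Bansal and Pruhs~\cite{BP} reduced GSP to geometric covering and obtained an
$O(\log\log nP)$-approximation in polynomial time. For identical release dates,
Cheung et al.~\cite{CMSV} gave a $(4+\eps)$-approximation. Antoniadis et
al.~\cite{AHMVW} gave a quasi-polynomial-time approximation scheme (QPTAS) for
that case, following a QPTAS of H\"ohn, Mestre and Wiese~\cite{HMW} for
unsplittable flow cover on a path. Weighted flow time without tariffs has a PTAS,
due to Armbruster, Rohwedder and Wiese~\cite{ARW23}.

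The closest result to ours is by the same three authors~\cite{ARW25}. For
quasi-polynomially bounded processing times they obtain, in quasi-polynomial time,
a $(2+\eps)$-approximation for GSP and a $(1+\eps)$-approximation for weighted
tardiness. On the negative side, GSP is strongly NP-hard. We are not aware of an
earlier result that excludes a PTAS.

\subsection{Our contribution}

In Section~\ref{sec:qptas} we give a QPTAS for \prob{} when $P$ is
quasi-polynomially bounded (Theorem~\ref{thm:qptas}). Release dates, costs,
tariffs and the length of the horizon are unrestricted. This lowers the ratio for
GSP from $2+\eps$ to $1+\eps$. It also gives approximation schemes for the
single-machine min-sum problems with release dates raised in~\cite{CMRSV}.

The algorithm cuts a time interval out of the horizon and solves the inside and
the outside independently. The two parts communicate through polylogarithmically
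many numbers, which are guessed. Recursion with guessed approximate profiles goes
back to Bansal et al.~\cite{BCES}. Paying for a few additional items in each size
and cost class is familiar from covering problems~\cite{HMW,ARW25}, and we use
deadlines and Hall's condition as in~\cite{BP}. The new ingredient is the choice
of the cut. The slack of a time interval is a submodular function. We use this to
make the jobs that leave any nearly tight interval recognizable from the input,
and to find a balanced interval that nearly tight intervals cross only in a
harmless way.

In Section~\ref{sec:hard} we show that GSP is APX-hard, so the bound on $P$ cannot
be dropped unless NP has quasi-polynomial-time algorithms. We also show that,
under the Exponential Time Hypothesis (ETH), there is no PTAS even for
polynomially bounded data (Theorem~\ref{thm:hard}). The reduction passes through a
capacitated covering problem on a tree. This is a relative of priority tree cover,
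which Chakrabarty, Grant and K\"onemann~\cite{CGK} proved APX-hard, and our sizes
of different magnitudes play the role of their priorities. Polynomially bounded
sizes offer only logarithmically many magnitudes. We therefore design gadgets in
which a single job transmits a label from a large alphabet.

\section{A QPTAS for general cost functions}\label{sec:qptas}

This section proves the following theorem.

\begin{theorem}\label{thm:qptas}
For every $\eps\in(0,1]$, a $(1+\eps)$-approximate schedule for \prob{} can be
computed deterministically in time $2^{O(\eps^{-1}\log^{10}(2nKP/\eps))}$ times a
polynomial in the input length.
\end{theorem}

After some preliminaries, we modify an optimal solution until it splits into two
parts with a short interface. Sections~\ref{sec:out}--\ref{sec:round} are
existence arguments. The algorithm, given in Section~\ref{sec:alg}, simply tries
all interfaces. It suffices to prove a ratio of $1+O(\eps)$.

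\subsection{Preliminaries and the slack function}

Let $N\ge4$ be a power of two. A \emph{slotted instance} has $T\le N$ slots and no
tariffs. Slot $\tau$ is the interval $[\tau-1,\tau]$ and has an integer capacity
$\kappa_\tau\in[0,N]$. The jobs have total size at most $N$, and their cost
functions take values in $\{0,\dots,N\}\cup\{\infty\}$. A schedule assigns each of
the $p_j$ units of job $j$ to a slot $\tau>r_j$, with at most $\kappa_\tau$ units
in slot $\tau$. Units of the same job may share a slot. Job $j$ pays $f_j(\tau)$
for the last slot $\tau$ that it uses.

\begin{lemma}\label{lem:slotted}
At a loss of a factor $1+\eps$, the problem \prob{} reduces to $N^{O(1)}$ slotted
instances, where $N$ is polynomial in $n$, $K$, $P$ and $1/\eps$.
\end{lemma}
\begin{proof}
Release dates and tariff changes divide the horizon into at most $n+K$ pieces.
Shifting the processing within a piece to its first slots does not increase the
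cost. So we keep only the first $nP$ slots of each piece. We give them capacity
one, renumber them, and translate release dates and cost functions accordingly.

For each kept slot $\tau$ add a unit job with release date $\tau-1$. It costs
nothing in slot $\tau$, and it costs the tariff of $\tau$ in any later slot.
Append a last slot that can hold all these jobs and in which the original jobs
have infinite cost. If an original job uses slot $\tau$, then the added job of
$\tau$ pays the tariff. Conversely, any original schedule extends at equal cost by
sending the added jobs of the used slots to the last slot.

Let $n'$ be the new number of jobs. Guess the largest cost $\Gamma$ of a job in an
optimal schedule, and replace all larger values by $\infty$. If $\Gamma>0$, round
the other values up to multiples of $\eps\Gamma/n'$ and scale them to integers.
The rounding adds at most $\eps\Gamma\le\eps\OPT$ to the optimum. \qed
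\end{proof}

From now on all instances are slotted. A \emph{deadline vector} $d$ gives each job
an integer $d_j\in(r_j,T]$. We call $[r_j,d_j]$ the \emph{window} of $j$ and put
$\cost(d)=\sum_jf_j(d_j)$. An \emph{interval} is a set $H=[a,b]$ with integers
$0\le a\le b\le T$. Its length is $|H|=b-a$, and $\kappa(H)$ is the total capacity
of the slots in it. Define
\[
\In(H)=\{j: a\le r_j,\ d_j\le b\},\qquad
\Out(H)=\{j: a\le r_j<b<d_j\},
\]
and the \emph{slack} $g(H)=\kappa(H)-p(\In(H))$. By Hall's theorem, some schedule
meets all deadlines if and only if $g(H)\ge0$ for all $H$. We then call $d$
\emph{feasible}. The optimum equals the least cost of a feasible $d$.

If two intervals $H$ and $H'$ have a common point, then
\begin{equation}\label{eq:sub}
g(H)+g(H')=g(H\cup H')+g(H\cap H')
+p\bigl(\In(H\cup H')\setminus(\In(H)\cup\In(H'))\bigr).
\end{equation}
Indeed, capacity is additive and $\In(H)\cap\In(H')=\In(H\cap H')$. For feasible
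$d$, each of the three terms on the right is therefore at most $g(H)+g(H')$.

Put $L=2\log_2N+2$. The \emph{scales} are the $L$ numbers
$1,2,4,\dots,2^{L-1}=2N^2$. Every slack is at most $N^2$. The \emph{scale of $H$}
is the least scale $\sigma>g(H)$. If $g(H)=0$ it equals $1$, and otherwise it is at
most $2g(H)$.

\subsection{Recognizing the jobs that leave an interval}\label{sec:out}

A \emph{box} is either a single job or a set of the form
\[
\{j:\ a\le r_j<b,\ \ \pi\le p_j<2\pi,\ \ f_j(\beta)\le c\}
\]
with non-negative integers $a,b,\pi,\beta,c\le N$. A job set is
\emph{$\ell$-simple} if it is a union of at most $\ell$ boxes. There are
$N^{O(\ell)}$ such sets, and they do not depend on a deadline vector. We show that,
after a cheap change of the deadlines, every set $\Out(H)$ is simple up to an error
proportional to the slack of $H$.

\begin{lemma}\label{lem:out}
Let $d^0$ be feasible and of finite cost, let $k\ge1$ be an integer, and put
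$\ell=kL^2$. There is a deadline vector $d\ge d^0$ with
$\cost(d)\le(1+24L^2/k)\cost(d^0)$ for which every interval $H$ has an
$\ell$-simple set $F(H)$ satisfying
\[
F(H)\subseteq\Out(H)\qquad\text{and}\qquad p(\Out(H)\setminus F(H))\le5\ell\,g(H).
\]
\end{lemma}
\begin{proof}
We write $\In_0$, $\Out_0$ and $g_0$ for the notions defined by $d^0$. Job $j$ has
\emph{class} $(\pi,c)$ if $\pi$ is the power of two with $\pi\le p_j<2\pi$, and $c$
is the least number in $\{0,1,2,4,\dots\}$ with $f_j(d^0_j)\le c$. There are at most
$L^2$ classes, and $c\le2f_j(d_j^0)$. The \emph{cell} of an interval of positive
length is the smallest dyadic subinterval of $[0,N]$ that contains it. An interval
contains the midpoint of its cell, so \eqref{eq:sub} applies to any two intervals
with the same cell.

\smallskip\noindent\emph{Construction.}
We do the following for every cell $Q$, scale $\sigma$ and class $(\pi,c)$, always
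with respect to $d^0$. Let $\mathcal H$ be the family of intervals with cell $Q$
and $g_0(H)<\sigma$, and put $m=\lceil\sigma/\pi\rceil$. Let $W$ be the set of jobs
of this class that are released in $Q$, but not at its right endpoint. Sort $W$ by
deadline and \emph{mark} the deadline of every $(km)$-th job.

Fix a marked deadline $\beta$. A \emph{candidate} is any job, in $W$ or not, with
$\pi\le p_j<2\pi$ and $f_j(\beta)\le c$. We select at most $12m$ candidates such
that, for every $H\in\mathcal H$,
\begin{equation}\label{eq:hit}
\text{all candidates in $\In_0(H)$ are selected, or at least $m$ of them are.}
\end{equation}
We use the following consequence of \eqref{eq:sub}. For $H,H'\in\mathcal H$, fewer
than $2\sigma/\pi\le2m$ candidates lie in $\In_0(H\cup H')$ but in neither
$\In_0(H)$ nor $\In_0(H')$.

Call $H\in\mathcal H$ \emph{light} if $\In_0(H)$ has fewer than $4m$ candidates,
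and \emph{heavy} otherwise. If there are light intervals, their union $G$ is
already the union of two of them. Thus $\In_0(G)$ has fewer than $10m$ candidates,
and we select them all.

If there are heavy intervals, let $H_1$ be one with the greatest left endpoint and
$H_2$ one with the least right endpoint. Select $m$ candidates in $\In_0(H_1)$ with
the earliest deadlines, and $m$ candidates in $\In_0(H_2)$ with the latest release
dates. Suppose that $H$ is heavy and that $\In_0(H)$ contains neither of these two
groups entirely. As $H$ starts no later than $H_1$, it must end before $H_1$ ends,
and $\In_0(H)\cap\In_0(H_1)$ has fewer than $m$ candidates. Likewise $H$ starts
after $H_2$ starts, and $\In_0(H)\cap\In_0(H_2)$ has fewer than $m$ candidates.
Hence $H\subseteq H_1\cup H_2$, and $\In_0(H)$ has fewer than $m+m+2m$ candidates.
This contradiction proves~\eqref{eq:hit}.

Let $d_j$ be the maximum of $d^0_j$ and all marks $\beta$ for which $j$ was
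selected.

\smallskip\noindent\emph{Cost.}
Fix $Q$, $\sigma$ and $(\pi,c)$. There are at most $|W|/(km)$ marks, and each adds
at most $12mc$ to the cost. The total is at most
$(24/k)\sum_{j\in W}f_j(d^0_j)$. A job belongs to $W$ for one class, at most $L$
cells and $L$ scales. The cost bound follows.

\smallskip\noindent\emph{The set $F(H)$.}
Let $H=[a,b]$ with $a<b$, as otherwise $\Out(H)$ is empty. Let $Q$ be its cell and
$\sigma$ its scale under $d$. Then $g_0(H)\le g(H)<\sigma$, so $H$ belongs to the
family $\mathcal H$ for $Q$ and $\sigma$.

Consider a class $(\pi,c)$. If it has a mark greater than $b$, let $\beta$ be the
least one, and put the box with parameters $a,b,\pi,\beta,c$ into $F(H)$. A job of
this box either lies in $\Out_0(H)\subseteq\Out(H)$ or is a candidate in
$\In_0(H)$. Every selected candidate in $\In_0(H)$ has moved to $\Out(H)$. If there
were $m$ of them, we would have $g(H)\ge m\pi\ge\sigma$. So by \eqref{eq:hit} all
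candidates in $\In_0(H)$ are selected, and the box is contained in $\Out(H)$.

A job of this class in $\Out_0(H)$ belongs to $W$. If it is not in the box, then
$b<d^0_j<\beta$, where we read $\beta=\infty$ if there is no mark after $b$. This
range contains no mark, so there are fewer than $km$ such jobs. If $\sigma\le\pi$,
then $m=1$ and we add them to $F(H)$ one by one. Otherwise $\sigma\ge2$ and
$m=\sigma/\pi$, so their total size is at most $2k\sigma\le4k\,g(H)$.

We have used at most $k$ boxes per class. The jobs in $\Out(H)\setminus\Out_0(H)$
have total size $g(H)-g_0(H)\le g(H)$. Altogether,
$p(\Out(H)\setminus F(H))\le(4kL^2+1)g(H)$. \qed
\end{proof}

\subsection{Choosing the interval}\label{sec:stable}

An \emph{end interval} of $I=[s,t]$ is a subinterval of $I$ that contains $s$ or
$t$. It may be a single point or all of $I$.

\begin{definition}[Stable interval]
An interval $I$ is \emph{$C$-stable} if the following holds. For every interval
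$H\not\subseteq I$ and every endpoint $x$ of $H$ that lies in $I$, some end interval
$Y$ of $I$ satisfies $x\in Y$ and $g(Y)\le C\,g(H)$.
\end{definition}

\begin{lemma}\label{lem:stable}
Let $T\ge4L$ and $w=\lfloor T/(4L)\rfloor$. Every feasible deadline vector has a
$17$-stable interval $I$ with $w\le|I|\le T-w$.
\end{lemma}
\begin{proof}
We construct $I$ in stages $i=1,\dots,L$. Put
\[
\sigma_i=2^{L-i},\qquad Z_i=[(L+1-i)w,\ T-(L+1-i)w].
\]
In stage $i$ an interval $H$ is \emph{tight} if $g(H)<\sigma_i$. It is \emph{large}
if it contains $Z_i$, \emph{small} if its overlap with $Z_i$ has length less than
$w$, and \emph{medium} otherwise. Stage $i$ proceeds as follows.
\begin{itemize}
\item If there is a tight medium interval, we \emph{restart} and let $I$ be this
interval. This happens in stage~1, where all intervals are tight.
\item Otherwise, we intersect $I$ with the tight large interval of greatest left
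endpoint and with that of least right endpoint, if tight large intervals exist. Let
$[s,t]$ be the result. We then take the union with two tight small intervals: one
that contains $s$ and reaches furthest to the left, and one that contains $t$ and
reaches furthest to the right. They exist because single points are tight and small.
\end{itemize}

\noindent\emph{Length.}
We claim that $I$ is medium at the end of each stage. Consider a stage $i$ without
restart. The intersections do not change $I\cap Z_i$. So $[s,t]$ overlaps $Z_{i-1}$
in length at least $w$ and does not contain it, and one of its endpoints lies in
$Z_{i-1}$. By symmetry let this be $s$. The left endpoint of $Z_i$ is at most $s-w$,
so a small interval through $s$ or $t$ cannot contain it. This proves the claim. As
$Z_L=[w,T-w]$, the final interval has the required length.

\smallskip\noindent\emph{Stability.}
Fix an interval $H$ and an endpoint $x$ of $H$. Call $I$ \emph{$\gamma$-good} if
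$x\notin I$, or $H\subseteq I$, or $x$ lies in an end interval $Y$ of $I$ with
$g(Y)\le\gamma$. Let $I$ be $\gamma$-good with $\gamma\ge g(H)$, and let the interval
$G$ meet $I$. We claim that $I\cup G$ and $I\cap G$ are $(\gamma+g(G))$-good. We may
assume that the new interval contains $x$ but not all of $H$. In each case we name
an end interval through $x$ whose slack is small enough by \eqref{eq:sub}.
\begin{itemize}
\item Consider $I\cup G$. If $x\notin I$, take $G$. Otherwise $Y$ exists. Either $Y$
is still an end interval, or it meets $G$ and we take $Y\cup G$.
\item Consider $I\cap G$. If $H\subseteq I$, take $H\cap G$. This is an end interval
because $H$ has points both inside and outside $I\cap G$. Otherwise $Y$ exists, and
we take $Y\cap G$.
\end{itemize}
Note also that right after a restart, $I$ is $g(I)$-good.

Let $\sigma_i$ be the scale of $H$, so that $H$ is tight in stage $i$. If this stage
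is not a restart, then $H$ is large or small. If $H$ is large, then
$[s,t]\subseteq H$. So $x$ lies outside $[s,t]$ or is one of its endpoints, and
$[s,t]$ is $0$-good. If $H$ is small, then either $x\notin[s,t]$, or $H\subseteq I$
holds after the two unions. In all these cases $I$ is $0$-good at some moment of
stage $i$.

Each stage $i'\ge i$ uses at most four intervals, each of slack at most
$\sigma_{i'}-1$. Hence the final interval is $\gamma$-good for
\[
\gamma=g(H)+4\sum_{i'\ge i}(\sigma_{i'}-1)\le g(H)+8(\sigma_i-1)\le17g(H).
\]
Since $H$ and $x$ were arbitrary, it is $17$-stable. \qed
\end{proof}

\subsection{Rounding the interface}\label{sec:round}

Two kinds of information cross the boundary of $I$: the deadlines of the jobs that
leave $I$, and the positions of the capacity in $I$ that other jobs use. We shorten
their descriptions in turn.

\begin{lemma}\label{lem:deadlines}
Let $d$ and $\ell$ be as in Lemma~\ref{lem:out}, and let $I=[s,t]$ be $17$-stable
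for $d$. There are a feasible $d'\le d$ and a $2L\ell$-simple set $F$ such that, with
respect to $d'$, the interval $I$ is $34$-stable, $F\subseteq\Out(I)$, and the jobs in
$\Out(I)\setminus F$ have $O(L\ell)$ distinct deadlines.
\end{lemma}
\begin{proof}
For each scale $\sigma$, let $Y_\sigma$ be the longest interval $[y,t]\subseteq I$ with
slack at most $17\sigma$. Among the intervals that contain $I$ and have slack at most
$18\sigma$, let $G_\sigma$ be one with the least right endpoint. If there is none, we
omit all terms involving $G_\sigma$. We claim that every $H=[a,b]$ with $a<t<b$ and
$g(H)<\sigma$ satisfies
\begin{equation}\label{eq:cover}
\Out(I)\cap\Out(H)\subseteq\Out(Y_\sigma)\cup\Out(G_\sigma).
\end{equation}
Let $j$ belong to the left side. If $a\le s$, then $H$ contains $I$, so $G_\sigma$ ends
by time $b$ and $j\in\Out(G_\sigma)$. If $a>s$, stability gives an end interval
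$Y\ni a$ with $g(Y)\le17\sigma$. If $t\in Y$, then $Y\subseteq Y_\sigma$ and
$j\in\Out(Y_\sigma)$. If $s\in Y$, then $Y\cup H=[s,b]$ has slack at most $18\sigma$,
and again $j\in\Out(G_\sigma)$. This proves \eqref{eq:cover}.

Let $F$ consist of the jobs in $\bigcup_\sigma(F(Y_\sigma)\cup F(G_\sigma))$ that are
released in $[s,t)$. This set is $2L\ell$-simple and contained in $\Out(I)$. Put a job
of $\Out(I)\setminus F$ into $R_\sigma$ for the least scale $\sigma$ at which it lies in
$\Out(Y_\sigma)\cup\Out(G_\sigma)$. Such a scale exists, since $Y_\sigma=I$ for the
largest one. By Lemma~\ref{lem:out}, $p(R_\sigma)\le175\ell\sigma$.

Sort $R_\sigma$ by deadline. Split it greedily into maximal consecutive groups in which
the jobs other than the first have total size at most $\sigma/8$. These jobs together
with the first job of the next group have size more than $\sigma/8$, so there are
$O(\ell)$ groups. Obtain $d'$ by lowering all deadlines in a group to that of its first
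job. They remain greater than $t$, so $\Out(I)$ does not change.

Let $H=[a,b]$ have scale $\sigma$ under $d$. A job $j$ that newly enters $\In(H)$
satisfies $a\le r_j<t<d'_j\le b<d_j$. By \eqref{eq:cover} it lies in $R_{\sigma'}$ for
some $\sigma'\le\sigma$. For each $\sigma'$, at most one group has deadlines on both
sides of $b$. So $H$ loses at most $\sum_{\sigma'\le\sigma}\sigma'/8<\sigma/4$ of its
slack. If $g(H)=0$, the loss is zero by integrality. Otherwise it is at most $g(H)/2$.
The new slack thus lies between $g/2$ and $g$, which gives feasibility and
$34$-stability. \qed
\end{proof}

A \emph{reservation} is an interval of positive length together with a non-negative
integer \emph{amount}. For a family of reservations, $\rho(H)$ denotes the total amount
of those contained in $H$. Given $I$, let $\kappa(H\setminus I)$ be the capacity of the
slots in $H$ that are not in $I$, and define the \emph{excess}
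\[
\ex(H)=p(\In(H)\setminus\In(I))-\kappa(H\setminus I).
\]
If $H$ meets $I$, then $g(H)=g(H\cap I)-\ex(H)$.

\begin{lemma}\label{lem:res}
Let $I=[s,t]$ have positive length and be $34$-stable for a feasible deadline vector.
There are $O(L)$ reservations on end intervals of $I$ such that
\begin{enumerate}
\item[(i)] $\rho(H)\le g(H)$ for all intervals $H\subseteq I$, and
\item[(ii)] $\rho(H)\ge\ex(H)$ for all intervals $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a schedule that meets the deadlines. For $Y\subseteq I$, let $\mu(Y)$ be the number
of units of jobs in $\Out(I)$ that it places in $Y$. Clearly $\mu(Y)\le g(Y)$. For an
integer $x\in I$, let $\nu(x)$ be the maximum of $0$ and all values $\ex([x,b])$ with
$b>t$. Then $\nu$ is non-increasing. At least $\ex([x,b])$ units of the jobs in
$\In([x,b])\setminus\In(I)$ are placed in $[x,t]$, and they belong to jobs in $\Out(I)$.
Hence
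\begin{equation}\label{eq:nu}
\nu(x)\le\mu([x,t])\le g([x,t]).
\end{equation}

Put $x_1=s$. While $\nu(x_i)>0$, let $x_{i+1}$ be the least $x>x_i$ with
$g([x,t])<\nu(x_i)$. It exists because $g([t,t])=0$. The sequence ends with some $x_v$
with $\nu(x_v)=0$. For $i<v$, reserve the amount $\nu(x_i)-\nu(x_{i+1})$ on
$[x_{i+1}-1,t]$. The amount reserved within $[x,t]$ is $\nu(x_i)$ if
$x_i\le x<x_{i+1}$, and it is $0$ if $x\ge x_v$. In both cases it lies between $\nu(x)$
and $g([x,t])$.

We now show that $v=O(L)$. Let $1<i<v$. Since $\nu(x_i)>0$, some $H_i=[x_i,b]$ with $b>t$
satisfies
\[
g(H_i)=g([x_i,t])-\nu(x_i)<\nu(x_{i-1})-\nu(x_i).
\]
By \eqref{eq:nu} and the choice of $x_{i+1}$,
\[
\mu([x_{i-1},x_{i+1}])\ge\nu(x_{i-1})-g([x_{i+1},t])>\nu(x_{i-1})-\nu(x_i)>g(H_i).
\]
Thus $\mu([x_{i-1},x_{i+1}])\ge\sigma/2$, where $\sigma$ is the scale of $H_i$. By
stability, $x_i$ lies in an end interval $Y_i$ with $\mu(Y_i)\le g(Y_i)\le34\sigma$.

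Divide the indices into at most $2L$ groups, according to $\sigma$ and to whether $Y_i$
contains $s$. Within a group the intervals $Y_i$ are nested. The largest of them contains
$[x_{i-1},x_{i+1}]$ for every index of the group except possibly the first and the last.
Every slot lies in at most two of the intervals $[x_{i-1},x_{i+1}]$. So a group has at
most $2+4\cdot34$ indices, and $v=O(L)$.

Apply the same construction with time reversed, using the jobs with $r_j<s<d_j\le t$ in
place of $\Out(I)$. This gives $O(L)$ reservations on intervals $[s,y]$. By
\eqref{eq:nu}, the total amount of each family is at most the number of units that the
corresponding jobs have in $I$. The two job sets are disjoint from each other and from
$\In(I)$, so the two totals add up to at most $g(I)$. Add one reservation on $I$ itself
to obtain $\rho(I)=g(I)$.

An interval $[x,t]$ with $x>s$ contains reservations of the first family only.
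Symmetrically, $[s,y]$ with $y<t$ contains reservations of the second family only. Other
proper subintervals of $I$ contain none. This proves (i), and it proves (ii) when $H$ has
one endpoint in $(s,t)$ and the other outside $I$. If $H\supseteq I$, then
$\ex(H)=g(I)-g(H)\le\rho(H)$. In the remaining cases $H$ lies in $I$ or shares no slot
with it, and then $\ex(H)\le0$. \qed
\end{proof}

\subsection{The recursive algorithm}\label{sec:alg}

\begin{definition}[Split]
An \emph{$h$-split} of a slotted instance with $T\ge4L$ consists of
\begin{itemize}
\item an interval $I=[s,t]$ with $w\le|I|\le T-w$, where $w=\lfloor T/(4L)\rfloor$;
\item an $h$-simple set $F$;
\item at most $h$ reservations with positive amounts. Each is either \emph{internal},
that is, on an end interval of $I$, or \emph{external}, that is, on an interval $[t,b]$.
\end{itemize}
The jobs $j\notin F$ with $s\le r_j<t$ are \emph{inner jobs}, and all others are
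\emph{outer jobs}. We require that the internal amounts sum to at most the total size of
the outer jobs, and the external amounts to at most that of the inner jobs.
\end{definition}

Each reservation gives rise to a \emph{dummy job} and a \emph{virtual slot}. The dummy job
has the amount as its size. It is released at the left endpoint of the reservation, and it
costs $0$ up to the right endpoint and $\infty$ afterwards. The virtual slot stands for the
interval of the reservation and has the amount as its capacity. A split defines two
instances.
\begin{itemize}
\item The \emph{inner instance} has the slots in $I$, the external virtual slots, the inner
jobs and the internal dummy jobs.
\item The \emph{outer instance} has the slots outside $I$, the internal virtual slots, the
outer jobs and the external dummy jobs.
\end{itemize}
In each instance we order the slots so that both their left and their right endpoints are
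non-decreasing. This is possible because internal reservations are on end intervals. A job
$j$ may use a slot that stands for $[a,b]$ if $r_j\le a$, and its cost there is $f_j(b)$.
Hence the usable slots form a suffix of the order, and costs are non-decreasing along it.
If $h\le w$, both instances are therefore slotted instances for the same $N$, with at most
$T-w+h$ slots.

\begin{lemma}\label{lem:split}
\begin{enumerate}
\item[(a)] For any split, finite-cost schedules of the inner and the outer instance can be
combined into a schedule of the given instance that costs at most the sum of their costs.
\item[(b)] For every integer $k\ge1$ there is an $h=O(kL^3)$ with the following property.
Every slotted instance with $T\ge4L$ and finite optimum has an $h$-split whose two optima
sum to at most $(1+24L^2/k)\OPT$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) In a schedule of finite cost, a dummy job uses only original slots within its
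reservation. Move each unit in a virtual slot to the place of a distinct unit of the
corresponding dummy job, and delete the dummy jobs. This respects capacities and release
dates, and no cost increases.

(b) Apply Lemmas~\ref{lem:out}, \ref{lem:stable}, \ref{lem:deadlines} and~\ref{lem:res}, in
this order, to an optimal deadline vector. We obtain a feasible $d$ of cost at most
$(1+24L^2/k)\OPT$, an interval $I$, a set $F\subseteq\Out(I)$, and $O(L)$ internal
reservations. The inner jobs are those in $\In(I)$ and those in $R=\Out(I)\setminus F$.

By Lemma~\ref{lem:res}(i), there is a schedule $\mathcal S_1$ within $I$ for $\In(I)$ and
the internal dummy jobs that meets all deadlines.

We claim that there is also a schedule $\mathcal S_2$ for the jobs outside $\In(I)$ that
uses the slots outside $I$ and the internal virtual slots, where each job uses only slots
contained in its window. These slots form a consecutive range in our order. The range is
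non-empty, since the window is not contained in $I$. If Hall's condition fails, it fails for
a set of jobs whose ranges have a consecutive union. This union consists of all slots
contained in $H=[\min r_j,\max d_j]$, where $j$ runs through the set. By
Lemma~\ref{lem:res}(ii), its capacity is
$\kappa(H\setminus I)+\rho(H)\ge p(\In(H)\setminus\In(I))$. So Hall's condition holds.

It remains to transfer the jobs of $R$ from $\mathcal S_2$ to $\mathcal S_1$. A unit of such
a job in an internal virtual slot takes the place of a unit of the corresponding dummy job
in $\mathcal S_1$. We then reduce each internal amount to the number of units of outer jobs
in its virtual slot. Every other unit of a job $j\in R$ is placed by $\mathcal S_2$ in
$[t,d_j]$. For each deadline $b$ that occurs in $R$, create an external reservation on
$[t,b]$ whose amount is the number of these units with $d_j=b$. Its dummy job takes their
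places in $\mathcal S_2$, and the units move to its virtual slot. Discard all reservations
of amount zero.

The result is a split with $O(L\ell)=O(kL^3)$ boxes and reservations, together with
schedules for its two instances in which each job $j$ pays at most $f_j(d_j)$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:qptas}]
Apply Lemma~\ref{lem:slotted}. Put $k=\lceil192L^4/\eps\rceil$, and let $h=O(L^7/\eps)$ be
given by Lemma~\ref{lem:split}(b).

If $T<16Lh$, we solve the instance exactly by a dynamic program that adds the jobs one at a
time and stores the used capacity of each slot. This takes time
$N^{O(T)}=2^{O(L^9/\eps)}$. Otherwise we enumerate all $N^{O(h)}=2^{O(L^8/\eps)}$
$h$-splits and solve both instances of each split recursively. We return the cheapest
schedule obtained from Lemma~\ref{lem:split}(a), or $\infty$ if there is none.

For $T\ge16Lh$ we have $w\ge T/(8L)$ and $h\le T/(16L)$. So both instances have at most
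$(1-1/(16L))T$ slots, and the recursion has depth at most $8L^2$. The running time is
$2^{O(L^{10}/\eps)}$. By Lemma~\ref{lem:split}(b) and induction, the approximation ratio is
at most $(1+24L^2/k)^{8L^2}\le e^{\eps}$. Since $L=O(\log(2nKP/\eps))$, the theorem
follows. \qed
\end{proof}

\section{Lower bounds for approximation schemes}\label{sec:hard}

We now show that neither the bound on $P$ nor the quasi-polynomial running time can be
avoided. By the sparsification lemma~\cite{IPZ}, ETH implies that satisfiability of 3-CNF
formulas with $n_0$ clauses cannot be decided in time $2^{o(n_0)}$.

\begin{theorem}\label{thm:hard}
There is a constant $\eps_0>0$ for which the following holds, even if all tariffs are zero
and every $f_j$ equals $0$ up to a due date, $1$ or $2$ from then up to a deadline, and
$\infty$ afterwards.
\begin{enumerate}
\item[(a)] It is NP-hard to approximate \prob{} within a factor $1+\eps_0$.
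\item[(b)] Under ETH, no $(1+\eps_0)$-approximation algorithm runs in time
$2^{O(\log^cn)}$ for a constant $c<3/2$, even on instances whose finite numbers are bounded
by a fixed polynomial in $n$.
\end{enumerate}
\end{theorem}

Both parts follow from one reduction with two choices of a parameter. We pass from formulas
to systems of inequalities, from these to a covering problem, and from there to scheduling.

\subsection{Systems of inequalities}

A \emph{system} has variables that take labels in $[q]=\{1,\dots,q\}$, and it has $m$
constraints. Constraint $i$ consists of the two \emph{occurrences} $o=2i-1$ and $o'=2i$. Each
occurrence $o$ has a variable $u(o)$ and a function $\varphi_o:[q]\to\{0,\dots,q\}$. A
labeling $z$ satisfies constraint $i$ if
\[
\varphi_o(z_{u(o)})+\varphi_{o'}(z_{u(o')})\ge q .
\]
We assume that every variable occurs. An equation $\varphi(z_u)=\psi(z_v)$ is expressed by
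two constraints, one with the functions $\varphi,\,q-\psi$ and one with $q-\varphi,\,\psi$.

We use the PCP theorem of quasi-linear size~\cite{Dinur} in the following form. There are a
constant $\gamma_0>0$ and a polynomial-time reduction that maps a 3-CNF formula with $n_0$
clauses to a 3-CNF formula $\Phi$ with $M\le n_0\log^{O(1)}n_0$ clauses. If the given formula
is satisfiable, so is $\Phi$. Otherwise every assignment violates at least $\gamma_0M$ clauses
of $\Phi$. The next lemma combines the standard grouping of clauses with the degree reduction
of Papadimitriou and Yannakakis~\cite{PY}.

\begin{lemma}\label{lem:csp}
There are absolute constants $\delta\in\mathbb N$ and $\gamma>0$ with the following property.
For $\lambda\in\{1,\lceil M^{1/3}\rceil\}$ and $q=8^{\lambda^2}$, we can construct from $\Phi$,
in time polynomial in $M$ and $q$, a system with $m=O(M/\lambda)$ constraints in which every
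variable occurs at most $\delta$ times. If $\Phi$ is satisfiable, so is the system. Otherwise
every labeling violates at least $\gamma m$ constraints.
\end{lemma}
\begin{proof}
Divide the clauses, and separately the at most $3M$ Boolean variables, into as few groups of
size at most $\lambda^2$ as possible. Each group becomes a variable of the system. The label of
a variable group encodes a truth assignment to its members. The label of a clause group encodes,
for each of its clauses separately, a satisfying assignment to the variables of that clause. In
both cases we map $[q]$ onto the set of possibilities.

For each pair of a clause group and a variable group, divide the clause--variable incidences
between them into as few batches of size at most $\lambda$ as possible. For $\lambda=1$ there
are at most $3M$ batches. For $\lambda=\lceil M^{1/3}\rceil$ there are at most
$3M/\lambda+3\lambda^2=O(M/\lambda)$. Each of the two labels induces a bit string on a batch.
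We read these strings as numbers and require them to be equal. If $\Phi$ is satisfiable, all
equations can be met. Otherwise, in any labeling, the assignment encoded by the variable groups
violates at least $\gamma_0M$ clauses. Each of them has an incidence on which the labels
disagree, so at least $\gamma_0M/\lambda$ equations fail.

Now give every occurrence its own copy of its variable. Require the copies of a variable to be
equal along the edges of a bounded-degree graph with constant edge expansion. Such graphs can be
constructed in polynomial time on any number of vertices; see~\cite{Dinur}. The number of
constraints grows by a constant factor, and satisfiability is preserved. Given a labeling of the
copies, assign each old variable its most frequent label, and let $D$ copies deviate from it.
Every other label is held by at most half of the copies of the variable, so $\Omega(D)$ of the new
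equations fail by expansion. If $\Phi$ is unsatisfiable, at least $\gamma_0M/\lambda-D$ of the old
constraints fail as well. In total, $\Omega(M/\lambda)$ constraints fail. \qed
\end{proof}

\subsection{A covering problem}

An instance of \emph{spider cover} has disjoint sequences of points, namely several \emph{legs}
and one \emph{handle}. A \emph{route} is a leg followed by the handle. Each point $v$ has an
integer demand $D_v\ge0$. Each \emph{item} has a positive integer size and a price, and it covers
a consecutive part of a route. A set of items is a \emph{cover} if, at every point $v$, its items
covering $v$ have total size at least $D_v$.

\begin{lemma}\label{lem:spider}
An instance of spider cover can be transformed in polynomial time into an instance of GSP whose
optimum is the least price of a cover. It has $O(1)$ jobs per point and item, and its numbers are
polynomial in the sizes, the demands and the number of jobs. Every job costs $0$ up to a due date,
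the price of an item from then up to a deadline, and $\infty$ afterwards. The due date and the
deadline may coincide.
\end{lemma}
\begin{proof}
Append a point of demand zero to the handle. Order the points leg by leg, with the handle last.
Let $\Lambda=1+\max_vD_v$. To each point $v$ we attach a \emph{filler job} of size $\Lambda$ and,
for each item that starts at $v$, a job of the size of that item. Define times as follows, with
$s_1=0$.
\begin{itemize}
\item For $v$ in leg $u$, let $t_v$ be $s_u-D_v$ plus the total size attached to the points of this
leg up to and including $v$. Let $s_{u+1}=t_v$ for the last point $v$ of the leg.
\item For $v$ in the handle, let $t_v$ be $-D_v$ plus the total size attached to all points up to and
including $v$.
\end{itemize}
By the choice of $\Lambda$, the times $t_v$ are positive and strictly increasing. The jobs of leg $u$
are released at $s_u$, and those of the handle at $0$. A job attached to $v$ has due date $t_v$. For
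a filler job this is also the deadline. The job of an item has deadline $t_{v'}$, where $v'$ follows
the last point of the item on its route. It pays the price of the item if it misses its due date.

Given a set of items, allow their jobs to run until their deadlines, and require all other jobs to
meet their due dates. It suffices to show that this is feasible exactly if the set is a cover. For
$v$ in leg $u$, the slack of $[s_u,t_v]$ is the total size of the chosen items covering $v$, minus
$D_v$. The same holds for $[0,t_v]$ if $v$ is in the handle. So feasibility implies that the set is
a cover.

For the converse, we check the remaining intervals that lead from a release date to a time $t_v$.
If $v$ is in a leg after leg $u$, the slack of $[s_u,t_v]$ is a sum of slacks of the first kind. If
$v$ is in the handle and $u>1$, then $[s_u,t_v]$ contains only windows of jobs from the legs
$u,u+1,\dots$. Here $t_v$ is at least the total size attached to all legs, and $s_u$ is at most the
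total size attached to the legs before $u$. So this slack is non-negative as well. \qed
\end{proof}

\subsection{The gadgets}

Consider a system in which every variable occurs at most $\delta$ times. Give occurrence $o$ the
magnitude
\[
\sigma_o=(2\delta+2)\,q\cdot8^{2m-o},
\qquad\text{and put}\qquad
B=q+1+\sum_{o=1}^{2m}\sum_{z=1}^q(\sigma_o+z).
\]

Each variable $u$ has a leg. Let $\delta_u$ be the number of its occurrences and $S_u$ the sum of
their magnitudes. The leg consists of the following points, in this order.
\begin{center}
\begin{tabular}{l@{\qquad}c@{\qquad}c@{\qquad}c}
\toprule
point & $a_r\ (r=0,\dots,q)$ & $b_r\ (r=1,\dots,q)$ & $c$\\
demand & $B-q+r$ & $S_u$ & $S_u+\delta_uq+q$\\
\bottomrule
\end{tabular}
\end{center}
The handle has one segment for each constraint $i=1,\dots,m$, in this order. With $o=2i-1$ and
$o'=2i$, the segment consists of the following points.
\begin{center}
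\begin{tabular}{l@{\quad}c@{\quad}c@{\quad}c@{\quad}c}
\toprule
point & $(o,r)\ (r=0,\dots,q)$ & $v^*$ & $(o',r)\ (r=0,\dots,q)$ & $w_r\ (r=0,\dots,q)$\\
demand & $\sigma_o$ & $qB$ & $qB+\sigma_{o'}$ & $(q+1-r)B$\\
\bottomrule
\end{tabular}
\end{center}
The items are listed below. The first three rows are repeated for every leg $u$, with $z\in[q]$ and
with $o$ running through the occurrences of $u$. The last two rows are repeated for every segment,
with $y\in\{0,\dots,q\}$ and with $o,o'$ its two occurrences.
\begin{center}
\begin{tabular}{l@{\qquad}l@{\qquad}l@{\qquad}l@{\qquad}c}
\toprule
item & size & first point & last point & price\\
\midrule
$Y_z$ & $B-z$ & $a_0$ & $b_z$ & 1\\
$Z_z$ & $q+\delta_u(q-z)$ & $a_{q-z+1}$ & $c$ & 1\\
$X_{o,z}$ & $\sigma_o+z$ & successor of $b_z$ & $(o,\varphi_o(z))$ & 1\\
\midrule
$V_y$ & $qB$ & successor of $(o,y)$ & predecessor of $w_y$ & 2\\
$W_y$ & $(y+1)B$ & successor of $(o',y)$ & $w_q$ & 2\\
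\bottomrule
\end{tabular}
\end{center}
A leg forces its $X$-items to agree on a label. A segment compares how far two $X$-items reach. Note
that all $X$-items together have size less than $B-q$. Let $C^*$ be $6m$ plus twice the number of
variables, so that $C^*\le10m$.

\begin{lemma}\label{lem:complete}
If the system is satisfiable, there is a cover of price $C^*$.
\end{lemma}
\begin{proof}
Fix a satisfying labeling. In a leg with label $z$, choose $Y_z$, $Z_z$ and all $X_{o,z}$. The item
$Y_z$ alone satisfies $a_0,\dots,a_{q-z}$ and $b_1,\dots,b_z$. Together with $Z_z$ it satisfies the
other points $a_r$. The $X$-items satisfy the other points $b_r$. Together with $Z_z$ they meet the
demand of $c$ exactly.

In a segment, choose $V_y$ and $W_{y'}$ with $y=\varphi_o(z_{u(o)})$ and
$y'=\varphi_{o'}(z_{u(o')})$. Each point $(o,r)$ is covered by $V_y$ or by the chosen $X$-item of
$o$. The point $v^*$ is covered by $V_y$. Each point $(o',r)$ is covered by $V_y$ and, in addition,
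by $W_{y'}$ or the chosen $X$-item of $o'$. This meets their demands. The points $w_r$ with $r<y$
receive at least $(q+1)B$. Those with $r\ge y$ receive at least $(y'+1)B\ge(q+1-y)B$, since
$y+y'\ge q$. \qed
\end{proof}

\begin{lemma}\label{lem:sound}
If there is a cover of price $C^*+\Delta$, then some labeling violates at most $(3\delta+1)\Delta$
constraints.
\end{lemma}
\begin{proof}
In every leg, the point $a_0$ forces a $Y$-item, and $a_q$ forces a second item of type $Y$ or $Z$. In
every segment, $v^*$ forces a $V$-item and $w_q$ forces a $W$-item. Let $\alpha\ge0$ be the price paid
for these four types beyond two items per leg and two per segment. Call a segment \emph{overfull} if it
has more than two items of types $V$ and $W$. There are at most $\alpha/2$ such segments.

Let $n_o$ be the number of chosen items $X_{o,z}$. Put $\eta=\sum_o\max\{n_o-1,0\}$, and let $\zeta$ be
the number of occurrences with $n_o=0$. Then $\Delta=\alpha+\eta-\zeta$.

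The $X$-items of occurrences before $o$ do not reach the points $(o,r)$. Call $o$ \emph{disturbed} if
the chosen $X$-items of later occurrences have total size at least $\sigma_o$. An item $X_{\bar o,z}$
has size at most $2\sigma_{\bar o}$, so a disturbed $o$ satisfies
\[
\sum_{\bar o>o}2\cdot8^{o-\bar o}\max\{n_{\bar o}-1,0\}\ \ge\ 1-\frac27 .
\]
The left sides sum to at most $2\eta/7$ over all $o$. Hence at most $2\eta/5$ occurrences are
disturbed.

Suppose that $n_o=0$ and $o$ is not disturbed. The demand of $(o,0)$ can then be met only if $o$ is the
second occurrence of its segment and this segment has at least two $V$-items. Therefore
$\zeta\le2\eta/5+\alpha/2$, and so $\Delta\ge\alpha/2+3\eta/5$. It follows that
\begin{equation}\label{eq:count}
\zeta\le2\eta/5+\alpha/2\le\Delta\qquad\text{and}\qquad\alpha+\eta\le2\Delta .
\end{equation}

Call a leg \emph{regular} if it has exactly two items of types $Y$ and $Z$, and exactly one item
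$X_{o,z_o}$ for each of its occurrences. At most $\alpha+\eta+\zeta\le3\Delta$ legs are not regular.
In a regular leg the $X$-items alone do not satisfy $c$, so its other two items are some $Y_z$ and
some $Z_{z'}$. The point $a_{q-z+1}$ has demand $B-z+1$ and must be covered by $Z_{z'}$, which gives
$z'\ge z$. If $z_o>z$ for some $o$, then $b_{z+1}$ receives at most
$S_u-\sigma_o+(2\delta+1)q<S_u$. So $z_o\le z$ for all $o$. Finally, the demand of $c$ gives
$\sum_oz_o\ge\delta_uz'$. Thus all $z_o$ equal $z$, and we give $u$ the label $z$. The variables of
the other legs get arbitrary labels.

Consider a constraint whose legs are regular, whose occurrences $o,o'$ are not disturbed, and whose
segment is not overfull. Let $V_y$ and $W_{y'}$ be the items of its segment. Neither covers $(o,y)$,
so the chosen $X$-item of $o$ must do so, and $y\le\varphi_o(z_{u(o)})$. At $(o',y')$ these two items
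supply only $qB$, so in the same way $y'\le\varphi_{o'}(z_{u(o')})$. The point $w_y$ has demand
$(q+1-y)B$ and receives less than $(y'+2)B$. Hence $y+y'\ge q$, and the constraint is satisfied.

At most $3\delta\Delta$ constraints involve a leg that is not regular. By \eqref{eq:count}, at most
$\Delta$ constraints have a disturbed occurrence or an overfull segment. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:hard}]
Lemmas~\ref{lem:csp}--\ref{lem:sound} turn $\Phi$ into an instance of GSP with cost functions of the
stated form. It has $n=\Theta(mq)$ jobs, and its finite numbers are at most $2^{O(m)}q^{O(1)}$. If
$\Phi$ is satisfiable, the optimum is at most $C^*\le10m$. Otherwise it is at least
$C^*+\gamma m/(3\delta+1)$. So for any fixed positive $\eps_0<\gamma/(30\delta+10)$, a
$(1+\eps_0)$-approximation decides satisfiability.

For $\lambda=1$ we have $q=8$, and the reduction takes polynomial time. This proves~(a).

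For $\lambda=\lceil M^{1/3}\rceil$ we have $m=O(\lambda^2)=O(\log q)$. All finite numbers are then at
most $q^{O(1)}\le n^{O(1)}$, and $\log n=\Theta(M^{2/3})$. The reduction takes time $2^{O(M^{2/3})}$
up to a polynomial factor, and an algorithm as in (b) would take time $2^{O(M^{2c/3})}$. Since $c<3/2$
and $M\le n_0\log^{O(1)}n_0$, both bounds are $2^{o(n_0)}$. This contradicts ETH and proves~(b). \qed
\end{proof}

\section{Conclusion}

We have determined which kinds of approximation schemes exist for preemptive single-machine scheduling
with release dates and general cost functions, with or without time-of-use tariffs. For polynomially
bounded processing times there is a QPTAS and, under ETH, no PTAS. For unrestricted processing times the
problem is APX-hard.

For fixed small $\eps$ and polynomially bounded data, the best running time has the form
$2^{\log^cn}$ with $c$ between $3/2$ and $10$, assuming ETH. We have not tried to optimize either bound.
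Our lower bounds use step functions that differ from job to job. They do not exclude a PTAS for weighted
flow time plus tariffs, and that question remains open. Our arguments also do not cover several machines,
where feasibility is no longer decided by intervals alone.

\end{document}
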